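# The Hasse principle for cubic hypersurfaces, assuming finiteness of Tate–Shafarevich groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a number field that contains no primitive cube root of unity, for example $\mathbf Q$. Assuming finiteness of Tate–Shafarevich groups, we prove the Hasse principle over $k$ for every smooth cubic hypersurface of dimension at least three. We also prove it for every smooth cubic surface whose 27 lines have Galois group $W(E_6)$ or its subgroup of index two. The proof is a descent on the intermediate Jacobians of the cubic threefolds $F(x)=dt^3$, as $d$ varies.

## 1. Introduction

Conjectures of Colliot-Thélène, Sansuc, Kato and Saito predict that the Brauer–Manin obstruction governs the existence of zero-cycles of degree one on smooth projective varieties over number fields. For rationally connected varieties it should also govern the existence of rational points. Harpaz and Wittenberg [HW] proved the zero-cycle conjecture for homogeneous spaces of connected linear groups. Linh and Wang [LW] showed that the algebraic Brauer group suffices for the existence problem on those spaces.

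Beyond homogeneous spaces, cubic surfaces and cubic hypersurfaces are the classical test case, and both existence problems are open for them. For smooth cubics of dimension at least three the obstruction vanishes, so the Hasse principle is expected.

### Previous results

* Over $\mathbf Q$, the Hasse principle holds for nonsingular cubic forms in at least ten variables (Heath-Brown [HB]) and in nine variables (Hooley [Ho1]). Hooley [Ho2] reached eight variables under a Riemann hypothesis for Hasse–Weil $L$-functions. Browning and Vishe [BV] treated nonsingular forms in ten variables over number fields. For arbitrary forms in ten variables over $\mathbf Q$, see the recent work [BBGW].
* Browning and Zanoli [BZ] proved the Hasse principle for a set of cubic surfaces over $\mathbf Q$ of density one.
* Assuming finiteness of Tate–Shafarevich groups, Swinnerton-Dyer [SD] proved it for many *diagonal* cubic surfaces over number fields without primitive cube roots of unity, and for *diagonal* cubic threefolds over $\mathbf Q$.
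* Building on Coray [Co] and Voisin [Vo], Alexeev and Schreieder [AS] proved that a cubic surface with a zero-cycle of degree one has a rational point.

To my knowledge, the Hasse principle for all smooth cubic forms in five, six or seven variables had not been deduced from any standard conjecture on primes, $L$-functions or abelian varieties. The same is true for cubic surfaces with Galois group $W(E_6)$.

### New results

Let $\omega$ be a primitive cube root of unity. Put $W=W(E_6)$, and let $W^+$ be its simple subgroup of index two. Call a smooth cubic surface over $k$ *Galois general* if the Galois group of its 27 lines contains $W^+$. We use the following standard conjecture.

**Hypothesis (Ш).** For every abelian variety $A/k$, the group $\text{Ш}(A/k)[3^\infty]$ is finite.

By Weil restriction, (Ш) passes to finite extensions of $k$.

**Theorem A.** *Let $k$ be a number field with $\omega\notin k$, and assume (Ш). Every Galois general smooth cubic surface over $k$ satisfies the Hasse principle.*

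Call a cubic form *determinantal* if over $\bar k$ it is the determinant of a $3\times3$ matrix of linear forms.

**Theorem B.** *Let $k$ be a number field with $\omega\notin k$, and assume (Ш). Let $V\subset\mathbf P^n_k$, $n\ge4$, be a cubic hypersurface that is not determinantal. If $V(k_v)\ne\varnothing$ for every place $v$, then $V(k)\neq\varnothing$. In particular:*

1. *Every smooth cubic hypersurface of dimension at least three over $k$ satisfies the Hasse principle. It is enough that the singular locus have codimension at least four in the hypersurface.*
2. *Every cubic form over $k$ in at least ten variables has a nontrivial zero.*

For $k=\mathbf Q$, part 1 gives the Hasse principle in the full range of [BBGW, Conjecture 1.2], subject to (Ш). Part 2 is included for fields other than $\mathbf Q$.

Theorems A and B are conditional. They come from the following unconditional result.

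**Theorem C.** *Let $k$ be a number field with $\omega\notin k$. Let $X=\{F=0\}\subset\mathbf P^3_k$ be a Galois general smooth cubic surface with points over every completion of $k$. There are a quadratic extension $K/k$ and an element $d\in K^\times$ such that the intermediate Jacobian $A$ of the threefold $F(x)=dt^3$ has*
$$\operatorname{Sel}_3(A/K)\cong\mathbf Z/3,$$
*and such that one of the following holds:*

* *$A(K)$ has rank one and $X(k)\ne\varnothing$;*
* *$A(K)$ is finite and $\text{Ш}(A/K)[3^\infty]\cong\mathbf Q_3/\mathbf Z_3$.*

So (Ш) is needed only for certain abelian fivefolds of Selmer corank one. The analogous finiteness statement for elliptic curves over $\mathbf Q$ has recently been announced (see [CTS]), but it does not cover these fivefolds. The theorem of [AS] is used only to pass from a zero-cycle of degree one to a rational point.

### Method

The Albanese torsor of the surface of lines on $F(x)=dt^3$ comes from a class $c\in H^1(k,M)$. Here $M$ is a five-dimensional $\mathbf F_3$-representation, and neither $M$ nor $c$ depends on $d$. We show that if this torsor is trivial, then $X$ has a zero-cycle of degree 8. We then choose $d$ so that $c$ generates the whole 3-Selmer group. The Cassels–Tate pairing is alternating, so under (Ш) the torsor must be trivial.

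This use of parity is Swinnerton-Dyer's idea [SD]. Morgan and Skorobogatov [MS] applied it to quartic del Pezzo surfaces through auxiliary abelian surfaces. The control of Selmer groups follows Mazur–Rubin [MR] and Harpaz–Skorobogatov [HS]. Over $\mathbf C$, the link between the 27 lines and the $\sqrt{-3}$-torsion of the intermediate Jacobian is due to Allcock, Carlson and Toledo [ACT].

## 2. A Galois module

In Sections 2–4, $k\subset\mathbf C$ is a number field with $\omega\notin k$, and $X=\{F=0\}$ is a Galois general smooth cubic surface. Write $\Gamma_k$ for the absolute Galois group and $\chi:\Gamma_k\to\{\pm1\}$ for its character on $\mu_3$. Dimensions of finite modules are taken over $\mathbf F_3$.

Let $E\subset\operatorname{Pic}X_{\bar k}$ be the lattice of classes of degree zero. Up to sign it is the root lattice $E_6$, and its roots are the differences of two skew lines. The bilinear form on $E/3E$ has a one-dimensional radical. Put
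$$M=(E/3E)/\text{radical},\qquad M'=\operatorname{Hom}(M,\mu_3)\cong M\otimes\chi .$$
For a line $\ell_0\subset X_{\bar k}$, the cocycle $w\mapsto w\ell_0-\ell_0$ defines a class $c\in H^1(W,M)$ independent of $\ell_0$. We also write $c$ for its pullbacks.

Deleting either end of the long chain of the Dynkin diagram gives a subsystem of type $D_5$, whose Weyl group is the stabiliser of a line. The lattice $D_5$ has discriminant 4, so $D_5/3D_5\to M$ is an isomorphism. Thus $W(D_5)$ acts on $M\cong\mathbf F_3^5$ by signed permutation matrices with an even number of minus signs. Such a matrix lies in $W^+$ exactly when its underlying permutation is even.

**Lemma 2.1.**

1. *$M$ is an irreducible $W^+$-module. It is the only nonzero $W^+$-quotient of $E/3E$ of dimension at most five.*
2. *$H^1(W^+,M)$ has dimension one and is generated by $c$.*

*Proof.* (1) The group of even sign changes acts on the five coordinate lines through distinct nontrivial characters, and $A_5$ permutes these lines transitively. So $M$ is irreducible.

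Any other nonzero proper quotient of $E/3E$ therefore has dimension one, and the perfect group $W^+$ acts trivially on it. But each root $r$ is sent to $-r$ by the product of reflections $s_rs_{r'}\in W^+$, where $r'$ is a root orthogonal to $r$. All roots would then vanish in the quotient, which is impossible.

(2) Let $H_1,H_2$ be the intersections of $W^+$ with the two subgroups $W(D_5)$ above. They generate $W^+$, because $W^+$ is generated by the products $s_0s_i$ of simple reflections, with $s_0$ the central node. Each $H_i$ has a normal 2-subgroup with no nonzero fixed vector in $M$. Hence $H^0(H_i,M)=H^1(H_i,M)=0$.

Any class in $H^1(W^+,M)$ is therefore represented by a cocycle that vanishes on $H_1$ and equals $w\mapsto wm-m$ on $H_2$, for some $m\in M$. The vector $m$ determines the cocycle and is fixed by $H_1\cap H_2$. This group contains the element $-1$ of $W(D_4)$, which acts as $\operatorname{diag}(-1,-1,-1,-1,1)$. So $\dim H^1(W^+,M)\le1$.

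Choose $\ell_0$ fixed by $H_1$. If $w\mapsto w\ell_0-\ell_0$ were a coboundary on $W^+$, it would vanish identically, since $M^{H_1}=0$. But its values include a root, and roots are nonzero in $M$. ∎

Let $L$ be the field generated by $\omega$ and the fields of definition of the 27 lines. Put $G=\operatorname{Gal}(L/k)\subset W\times\{\pm1\}$, the second projection being $\chi$. The commutator subgroup of $G$ is $W^+\times1$, and it has index 2 or 4. In particular, $G$ has no quotient of order three.

**Lemma 2.2.**

1. *$H^1(G,M)=\mathbf F_3c\neq0$ and $H^1(G,M')=0$.*
2. *For one of the two orderings $(N,N')$ of $\{M,M'\}$, there are $g_1,g_2\in G$ of order prime to 3 with*
$$(\dim N^{g_1},\dim N'^{g_1})=(1,0),\qquad(\dim N^{g_2},\dim N'^{g_2})=(1,4).$$
*In particular, $M$ and $M'$ are not isomorphic.*

*Proof.* (1) Restriction identifies these groups with the $G$-invariants of $H^1(W^+,M)$ and of $H^1(W^+,M)\otimes\chi$. The generator $c$ is invariant because it extends to $G$. The character $\chi$ is nontrivial.

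(2) An element $(w,-1)$ acts as $w$ on $M$ and as $-w$ on $M'$. Since $\chi\ne1$, the group $G$ contains $W^+\times\{-1\}$ or $(W\smallsetminus W^+)\times\{-1\}$.

In the first case take $N=M$. For $g_1$ let $w$ be a 5-cycle, and for $g_2$ let $w=\operatorname{diag}(-1,-1,-1,-1,1)$.

In the second case take $N=M'$. For $g_1$ let $w$ be a Coxeter element of $W(D_5)$. It has order 8 and characteristic polynomial $(z^4+1)(z+1)$. For $g_2$ let $w$ be a transposition. ∎

## 3. Cyclic cubic threefolds

For $d\in k^\times$, let $Y_d\subset\mathbf P^4$ be the smooth cubic threefold $F(x)=dt^3$. Its section $t=0$ is $X$. Let $\Phi_d$ be its variety of lines, which is a smooth projective geometrically connected surface.

Let $A_d$ be the Albanese variety of $\Phi_d$, and let $\alpha:\Phi_d\to J^1_d$ be the canonical map to the Albanese torsor. Write $J_d^j$ for the $j$-th multiple of this torsor. Then $\bigsqcup_{j\in\mathbf Z}J^j_d$ is a $k$-group scheme with identity component $A_d$.

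We use three known facts, valid for every smooth cubic threefold. We omit the subscript $d$ in stating them.

**(F1)** The map $\alpha$ is an embedding. The Abel–Jacobi map identifies $A_{\mathbf C}$ with the five-dimensional intermediate Jacobian of $Y_{\mathbf C}$. The divisor $\Theta=\alpha(\Phi)-\alpha(\Phi)$ defines a principal polarisation. See [CG] and [Be].

**(F2)** There is a group isomorphism $\operatorname{CH}_1(Y_{\mathbf C})\to\bigsqcup_jJ^j(\mathbf C)$ sending each line $\ell$ to $\alpha(\ell)$. This is the bijectivity of the Abel–Jacobi map; see [Mu] and [BS]. Since lines generate the group, the isomorphism commutes with $\operatorname{Aut}(\mathbf C/k)$.

**(F3)** Let $\mathcal M$ be the moduli space of stable rank two vector bundles on $Y$ with $c_1=0$ and $c_2$ of degree 2. The second Chern class in the Chow group defines an isomorphism of $\mathcal M_{\mathbf C}$ onto a dense open subset of $J^2_{\mathbf C}$. This is due to Markushevich–Tikhomirov, Iliev–Markushevich and Druel; see [Be, Proposition 5.2].

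**Proposition 3.1.** *If $J^1_d(k)\ne\varnothing$, then $X$ has a zero-cycle of degree 8.*

*Proof.* The smooth variety $J^2_d$ then has a $k$-point. Let $\kappa$ be its function field. Choose a complex point $\xi$ in the open set of (F3) that lies over the generic point of $J^2_d$. This embeds $\kappa$ in $\mathbf C$.

There is a unique $[\mathcal V]\in\mathcal M(\mathbf C)$ with $c_2(\mathcal V)=\xi$. By (F2) and uniqueness, it is fixed by $\operatorname{Aut}(\mathbf C/\kappa)$. The moduli space is defined over $k$, so $[\mathcal V]\in\mathcal M(\kappa)$. Hence $\mathcal V$ is defined over a finite Galois extension $\kappa'/\kappa$, and there are isomorphisms $\sigma^*\mathcal V\cong\mathcal V$ for all $\sigma\in\operatorname{Gal}(\kappa'/\kappa)$.

Stable bundles are simple, so these isomorphisms are unique up to scalars. The induced isomorphisms on $\mathcal End(\mathcal V)$ are therefore canonical and satisfy the cocycle condition. Thus $\mathcal End(\mathcal V)$ descends to a vector bundle on $(Y_d)_\kappa$. Its second Chern class has degree
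$$\deg\bigl(4c_2(\mathcal V)-c_1(\mathcal V)^2\bigr)=8.$$
Restricting to $t=0$ gives a zero-cycle of degree 8 on $X_\kappa$.

Take a regular system of parameters at a $k$-point of $J^2_d$. Successive specialisation along these parameters [Fu, §20.3] gives a degree-preserving map $\operatorname{CH}_0(X_\kappa)\to\operatorname{CH}_0(X)$. ∎

The group scheme $\mu_3$ acts on $Y_d$ by scaling $t$. It therefore acts on $A_d$, preserving $\Theta$. Since $Y_d/\mu_3=\mathbf P^3$, there are no nonzero invariants in $H_3(Y_d(\mathbf C),\mathbf Q)$. By (F1), $1+[\omega]+[\omega^2]=0$ on $A_d$.

Consequently $\theta=[\omega]-[\omega^2]$ satisfies
$$\theta^2=-3,\qquad\theta^\dagger=-\theta,\qquad{}^\sigma\theta=\chi(\sigma)\theta\quad(\sigma\in\Gamma_k),$$
where $\dagger$ is the Rosati involution. Its kernel is $A_d^{\mu_3}$, of order $3^5$.

Let $B_d$ be the quadratic twist of $A_d$ by $\chi$, with its induced principal polarisation. Then $\theta$ and $-\theta$ define mutually dual $k$-isogenies
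$$\varphi:A_d\to B_d,\qquad\psi:B_d\to A_d,\qquad\psi\varphi=3,\quad\varphi\psi=3.$$

**Proposition 3.2.** *There are Galois isomorphisms $A_d[\varphi]\cong M$ and $B_d[\psi]\cong M'$. The image of $c$ in $H^1(k,A_d)$ is $[J^1_d]$. These identifications are compatible with the isomorphisms*
$$Y_{d\delta^3}\to Y_d,\qquad(x,t)\mapsto(x,\delta t),$$
*for $\delta\in\bar k^\times$ with $\delta^3\in k$.*

*Proof.* By (F2), the inclusion $X\subset Y_d$ gives a Galois-equivariant homomorphism
$$\operatorname{Pic}X_{\bar k}\to\bigsqcup_jJ^j_d(\bar k),\qquad\ell\mapsto\alpha(\ell).$$
Since $\mu_3$ fixes $X$ pointwise, it maps $E$ into $A_d^{\mu_3}=A_d[\varphi]$. The image is nonzero because $\alpha$ is injective. The target is killed by 3 and has dimension five. By Lemma 2.1(1), the map induces an isomorphism $M\cong A_d[\varphi]$. Cartier duality gives the second isomorphism.

The torsor $J^1_d$ has cocycle $\sigma\mapsto\alpha(\sigma\ell_0)-\alpha(\ell_0)$, which is the image of $c$. Finally, the displayed isomorphisms are the identity on $X$. ∎

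## 4. Selmer groups

### Local conditions

For each place $v$, put
$$\mathcal L_{v,d}(M)=\ker\bigl(H^1(k_v,M)\to H^1(k_v,A_d)\bigr),$$
$$\mathcal L_{v,d}(M')=\ker\bigl(H^1(k_v,M')\to H^1(k_v,B_d)\bigr).$$
These are the Kummer images of $B_d(k_v)$ and $A_d(k_v)$ for two dual isogenies. By Tate's local duality for abelian varieties [Mi, I.3], they are exact annihilators of each other. By Proposition 3.2, they depend only on the class of $d$ in $k_v^\times/k_v^{\times3}$.

For $N\in\{M,M'\}$, write $N'$ for the other module. Let $\operatorname{Sel}_d(N)\subset H^1(k,N)$ be the finite Selmer group defined by these local conditions.

Fix a finite set $S$ of places containing the archimedean places, those above 3, those ramified in $L$, and those of bad reduction for $A_1$.

**Lemma 4.1.** *Let $v\notin S$ and $N\in\{M,M'\}$.*

1. *If $3\mid v(d)$, then $\mathcal L_{v,d}(N)=H^1_{\rm ur}(k_v,N)$.*
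2. *If $3\nmid v(d)$, then $\mathcal L_{v,d}(N)\cap H^1_{\rm ur}(k_v,N)=0$ and $\dim\mathcal L_{v,d}(N)=\dim H^0(k_v,N')$.*

*Proof.* (1) Both $A_d$ and $B_d$ become isomorphic to $A_1$ over an unramified extension of $k_v$, so they have good reduction. The assertion is the usual description of the Kummer image at a place of good reduction that does not divide the degree of the isogeny.

(2) Inertia acts trivially on $A_1[3^\infty]$, and $k_v(d^{1/3})/k_v$ is ramified. So inertia acts on $A_d[3^\infty]$ through a surjection onto $\mu_3$. The same holds for $B_d$, since $\chi$ is unramified at $v$. Hence
$$A_d(k_v^{\rm nr})[3^\infty]=M,\qquad B_d(k_v^{\rm nr})[3^\infty]=M'.$$

Since $v\nmid3$, the group $B_d(k_v)$ is the product of its 3-primary torsion and a 3-divisible group. Thus $\mathcal L_{v,d}(M)$ is the Kummer image of $H^0(k_v,M')$.

Suppose that $b\in H^0(k_v,M')$ has unramified Kummer image. Then $b=\varphi(a)$ with $a\in A_d(k_v^{\rm nr})$. We have $3a=\psi(b)=0$, so $a\in M$ and $b=0$. This proves both claims for $M$. The argument for $M'$ is symmetric. ∎

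### Auxiliary primes

**Lemma 4.2.** *Let $S'\supset S$ be finite, let $a_v\in k_v^\times$ for $v\in S'$, and let $g\in G$. Let $I$ be a possibly empty subset of $\{M,M'\}$. For each $N\in I$, assume that $N^g\ne0$, and let $x_N\in H^1(k,N)$ have nonzero restriction to $L$.*

*Then there are a prime $\mathfrak p\notin S'$ and an element $\pi\in k^\times$ such that:*

* *the Frobenius of $\mathfrak p$ in $G$ is conjugate to $g$;*
* *each $x_N$ is unramified and nonzero at $\mathfrak p$;*
* *$\pi\in a_vk_v^{\times3}$ for all $v\in S'$;*
* *$v_{\mathfrak p}(\pi)\equiv1\pmod 3$, and $3\mid v(\pi)$ for all other $v\notin S'$.*

*Proof.* Let $H$ be the maximal abelian extension of $k$ of exponent 3 unramified outside $S'$. By class field theory, it is finite and
$$\operatorname{Gal}(H/k)=\mathbf A_k^\times\Big/\,k^\times(\mathbf A_k^\times)^3\prod_{v\notin S'}\mathcal O_v^\times .$$
Since $G$ has no quotient of order three, $H\cap L=k$.

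Choose cocycles representing the $x_N$. Together with restriction to $H$, they give a homomorphism
$$\Gamma_L\longrightarrow\operatorname{Gal}(H/k)\times\prod_{N\in I}N .$$
Its image is a $G$-submodule, where $G$ acts trivially on the first factor. The image surjects onto every factor, since $H\cap L=k$ and each $N$ is irreducible. No two factors share a composition factor, by Lemmas 2.1 and 2.2. So the homomorphism is surjective.

We can therefore choose a lift $\sigma\in\Gamma_k$ of $g$ with two properties. First, $x_N(\sigma)\notin(g-1)N$ for each $N\in I$. Second, $\sigma|_H$ is the inverse of the class of the idèle $(a_v)_{v\in S'}$.

By Chebotarev's theorem, there is a prime $\mathfrak p\notin S'$ that is unramified, with Frobenius $\sigma$, in a finite Galois extension through which all these data factor. Evaluation at Frobenius identifies $H^1_{\rm ur}(k_{\mathfrak p},N)$ with $N/(g-1)N$. This gives the first two assertions.

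The idèle with components $a_v$ on $S'$, a uniformiser at $\mathfrak p$, and 1 elsewhere has trivial image in $\operatorname{Gal}(H/k)$. It is therefore the product of some $\pi\in k^\times$, a cube, and an element of $\prod_{v\notin S'}\mathcal O_v^\times$. This gives the last two assertions. ∎

Call $d$ *admissible* if $c\in\operatorname{Sel}_d(M)$, that is, if $J^1_d$ has points everywhere locally. For admissible $d$, let $r_d(N)$ be the dimension of the image of $\operatorname{Sel}_d(N)$ in $H^1(L,N)$. By Lemma 2.2(1) and inflation–restriction,
$$r_d(M)=\dim\operatorname{Sel}_d(M)-1,\qquad r_d(M')=\dim\operatorname{Sel}_d(M').$$

Let $d$ be admissible, and let $g\in G$ have order prime to 3. Apply Lemma 4.2 with
$$S'=S\cup\{v:3\nmid v(d)\},\qquad a_v=1\quad(v\in S').$$
We call the passage from $d$ to $d'=d\pi$ a *$g$-step*. We say that the step *detects* the chosen classes $x_N$. It changes the local conditions only at $\mathfrak p$.

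**Lemma 4.3.** *After a $g$-step, $d'$ is admissible. For either ordering $(N,N')$ of $\{M,M'\}$:*

1. *$r_{d'}(N)-r_{d'}(N')=r_d(N)-r_d(N')+\dim N'^g-\dim N^g$.*
2. *If $\operatorname{Sel}_d(N)\to H^1_{\rm ur}(k_{\mathfrak p},N)$ is surjective, then*
$$\operatorname{Sel}_{d'}(N')=\{y\in\operatorname{Sel}_d(N'):y_{\mathfrak p}=0\}.$$

*Proof.* The class $c$ comes from $G$, and its restriction to $\langle g\rangle$ vanishes. So $c_{\mathfrak p}=0$, and $d'$ is admissible.

(1) The Greenberg–Wiles formula [NSW, 8.7.9] gives
$$\dim\operatorname{Sel}_d(N)-\dim\operatorname{Sel}_d(N')=\sum_v\bigl(\dim\mathcal L_{v,d}(N)-\dim H^0(k_v,N)\bigr),$$
because $N$ and $N'$ have no global invariants. By Lemma 4.1, the term at $\mathfrak p$ changes from $0$ to $\dim N'^g-\dim N^g$.

(2) Let $y\in\operatorname{Sel}_{d'}(N')$ and $x\in\operatorname{Sel}_d(N)$. Their local pairings vanish at every $v\ne\mathfrak p$. By global reciprocity, the pairing at $\mathfrak p$ vanishes too.

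By the surjectivity assumption, $y_{\mathfrak p}$ annihilates $H^1_{\rm ur}(k_{\mathfrak p},N)$, so it is unramified. Lemma 4.1(2) then gives $y_{\mathfrak p}=0$. This proves one inclusion, and the other is clear. ∎

**Proposition 4.4.** *If an admissible $d$ exists, then there is one with $\operatorname{Sel}_d(M)=\mathbf F_3c$ and $\operatorname{Sel}_d(M')=0$.*

*Proof.* Take $(N,N')$, $g_1$ and $g_2$ as in Lemma 2.2(2). We must make $r_d(N)=r_d(N')=0$.

Each $g_2$-step increases $r_d(N)-r_d(N')$ by 3. After finitely many such steps we have $r_d(N)>r_d(N')$, and further $g_2$-steps preserve this inequality.

Suppose now that $r_d(N')>0$. Both Selmer groups then contain classes with nonzero restriction to $L$. Take a $g_2$-step that detects one class in each. Since $H^1_{\rm ur}(k_{\mathfrak p},N)$ has dimension one, Lemma 4.3(2) applies, and $r_d(N')$ strictly decreases. Repeating this, we reach $r_d(N')=0$.

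Finally, suppose that $r_d(N)>0$. Take a $g_1$-step that detects a class in $\operatorname{Sel}_d(N)$. The groups $H^1_{\rm ur}(k_{\mathfrak p},N)$ and $H^1_{\rm ur}(k_{\mathfrak p},N')$ have dimensions one and zero. So Lemma 4.3(2) applies in both orderings. It shows that $r_d(N')$ stays zero and that $r_d(N)$ decreases by one. Repeating this completes the proof. ∎

### Proof of Theorems C and A

*An admissible twist exists over a quadratic extension.* For each $v\in S$, choose a point $x\in X(k_v)$. The quadratic part of the equation of $X$ on its tangent plane at $x$ is a binary form. This form has a nontrivial zero over an extension $K'_v/k_v$ of degree at most two. So there is a vector $y$ over $K'_v$, independent of $x$, with
$$F(sx+ty)=F(y)\,t^3 .$$
If $F(y)\neq0$, put $a_v=F(y)$. The threefold $F=a_vt^3$ then contains the line $\{(sx+ty,\,t)\}$. If $F(y)=0$, then $X$ itself contains a line over $K'_v$, and we put $a_v=1$.

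By weak approximation, choose a quadratic extension $K/k$ whose completions above each $v\in S$ contain $K'_v$, and which is ramified at some place outside $S$. Then $K\cap L=k$. So $\omega\notin K$ and $X_K$ is Galois general. We now apply the preceding results over $K$, with $S$ replaced by the places above it.

Lemma 4.2, with $S'=S$, $g=1$, $I=\varnothing$ and these $a_v$, gives an element $d=\pi$ and a prime $\mathfrak p$. At the places of $S$, the threefold $Y_d$ contains a line, so $J^1_d$ has a point. At $\mathfrak p$, the class $c$ vanishes. At every other place $c$ is unramified, and Lemma 4.1(1) applies. Hence $d$ is admissible.

*The 3-Selmer group.* Replace $d$ by the element given by Proposition 4.4, and put $A=A_d$. Consider the exact sequence
$$0\to M\to A[3]\xrightarrow{\ \varphi\ }M'\to0 .$$
Neither $M$ nor $M'$ has nonzero invariants. So $A(K)[3]=0$, and there is an exact sequence
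$$0\to\operatorname{Sel}_d(M)\to\operatorname{Sel}_3(A/K)\to\operatorname{Sel}_d(M').$$
Thus $\operatorname{Sel}_3(A/K)\cong\mathbf Z/3$, and
$$\operatorname{rank}A(K)+\dim\text{Ш}(A/K)[3]=1 .$$

*Rank zero.* In this case $\text{Ш}(A/K)[3^\infty]$ is either a nonzero finite cyclic group or $\mathbf Q_3/\mathbf Z_3$. The principal polarisation comes from the $K$-rational divisor $\Theta$. If the group were finite, it would therefore carry a nondegenerate alternating Cassels–Tate pairing [PS]. A nonzero cyclic group has no such pairing, so the group is $\mathbf Q_3/\mathbf Z_3$.

*Rank one.* In this case $\text{Ш}(A/K)[3]=0$. The class $[J^1_d]$ lies in this group, so $J^1_d(K)\ne\varnothing$. By Proposition 3.1, $X_K$ has a zero-cycle of degree 8, and so $X$ has one of degree 16. Intersecting $X$ with a general $k$-line gives a zero-cycle of degree 3. Hence $X$ has a zero-cycle of degree one, and $X(k)\ne\varnothing$ by [AS].

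This proves Theorem C. Hypothesis (Ш) excludes the case of rank zero, which proves Theorem A. ∎

## 5. Cubic hypersurfaces

To prove Theorem B, we cut $V$ down to a cubic surface with points everywhere locally. The following lemma, which is classical for smooth $V$, controls the Galois group of that surface.

**Lemma 5.1.** *Let $V\subset\mathbf P^n_{\mathbf C}$, $n\geq4$, be an integral cubic hypersurface with $\dim\operatorname{Sing}V\le n-4$. Suppose that $V$ is not a cone, is not determinantal, and contains no linear space of dimension $n-2$. Let $\Pi$ be a general plane. Then the family of smooth surfaces $V\cap\Lambda$, where $\Lambda\cong\mathbf P^3$ contains $\Pi$, has monodromy group $W$.*

*Proof.*

**Step 1: a threefold section.** We find a section $T=V\cap\mathbf P^4$ that has a smooth hyperplane section, is not a cone, and has the following property: the variety $\mathcal F$ of lines lying on smooth hyperplane sections of $T$ is irreducible.

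A threefold with a smooth hyperplane section has isolated singularities. Also, $\mathcal F$ has pure dimension two. Indeed, the pairs (line, smooth hyperplane section containing it) form an étale cover of an open subset of the dual $\mathbf P^4$, and they form an open subset of a $\mathbf P^2$-bundle over $\mathcal F$.

If $V$ is smooth, take any smooth $T$. Its surface of lines is irreducible.

Otherwise, put a singular point at $p=(1:0:\dots:0)$. Then $V$ has equation $x_0Q+R=0$, where $Q$ and $R$ are coprime forms in $x_1,\dots,x_n$ of degrees two and three. We have $Q\neq0$ because $V$ is not a cone. Let $Z=\{Q=R=0\}\subset\mathbf P^{n-1}$. Every hyperplane section of $V$ is integral, since it is a cubic with no linear component.

Suppose that $Z$ has an irreducible component of degree at most three. Let $D\subset V$ be the cone over it with vertex $p$. If $D$ spans $\mathbf P^n$, it is a variety of minimal degree and codimension two. Its ideal is then generated by the $2\times2$ minors of a $2\times3$ matrix of linear forms [EH], which makes $V$ determinantal. So $D$ lies in a hyperplane $l=0$ and equals $V\cap\{l=0\}$. Since $D$ is a cone with vertex $p$, the form $l$ divides $Q$.

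This leaves three cases.

* **(a)** $Q$ is irreducible. Every component of $Z$ has degree at least four, so the complete intersection $Z$, of degree six, is integral.
* **(b)** $Q=l_1l_2$ with $l_1,l_2$ independent. Then $Z$ is the reduced union of the two integral cubics $Z_i=\{l_i=R=0\}$.
* **(c)** $Q=l_1^2$. Then $Z$ is supported on the integral cubic $Z_1=\{l_1=R=0\}$.

Let $T$ be the section of $V$ by a general $\mathbf P^4$ through $p$. It has a smooth hyperplane section, because a general $\mathbf P^3$ cuts $V$ in a smooth surface. It is not a cone: a cubic cone with isolated singularities is singular only at its triple point, whereas $p$ is a double point of $T$.

Restrict $Q$, $R$ and $Z$ to the corresponding $\mathbf P^3$. By Bertini's theorem, $Z$ is now a curve as described in (a), (b) or (c). In particular it contains no line. The differentials $dQ$ and $dR$ do not both vanish at a point $q\in Z$, since $T$ would then be singular along the line $pq$. So the tangent spaces of $Z$ have dimension at most two.

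A line of $T$ that misses $p$ is the graph $x_0=\lambda$ of a linear form $\lambda$ on a line $m\subset\mathbf P^3$, with $\lambda Q+R=0$ on $m$. Since $m\not\subset Z$, we have $Q|_m\neq0$. Thus $m$ determines $\lambda$, and $m\cap\{Q=0\}$ is a subscheme of $Z$ of length two.

In cases (a) and (b), the nonreduced subschemes of $Z$ of length two form a family of dimension at most one. The reduced ones that occur come from the irreducible surface $Z\times Z$ in case (a), and from $Z_1\times Z_2$ in case (b). In case (c), the subschemes that occur are nonreduced, and they come from a $\mathbf P^1$-bundle over $Z_1$.

In every case, $\mathcal F$ maps injectively into the union of one irreducible surface and a set of dimension at most one. Since $\mathcal F$ has pure dimension two, it is irreducible.

**Step 2: transitivity on roots.** Let $\Delta\subset W$ be the monodromy group of the smooth hyperplane sections of $T$. Two skew lines span a unique hyperplane. So the variety of smooth sections equipped with an ordered pair of skew lines is an open subset of $\mathcal F\times\mathcal F$, and is irreducible. Hence $\Delta$ is transitive on ordered pairs of skew lines, and therefore on roots.

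**Step 3: a reflection.** By projective biduality, the closure of a general fibre of the Gauss map of $T$ is a linear space. On this space, the partial derivatives of the equation of $T$ are multiples of a single quadratic form. If the space had positive dimension, it would therefore meet $\operatorname{Sing}T$. Since $\operatorname{Sing}T$ is finite, $T$ would be a cone. So the dual variety of $T$ is a hypersurface.

A general tangent hyperplane is then tangent at exactly one smooth point, where the section has an ordinary double point. It misses $\operatorname{Sing}T$, since otherwise all tangent hyperplanes would pass through one point and $T$ would be a cone. By the Picard–Lefschetz formula, $\Delta$ contains a reflection. By Step 2 it contains every reflection, so $\Delta=W$.

**Step 4: a general plane.** By Zariski's theorem on fundamental groups, a general pencil of hyperplane sections of $T$ has monodromy $W$. Its base plane $\Pi_0$ therefore has the property required in the lemma.

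Finitely many loops generating this monodromy deform to the families attached to nearby planes. So the set of planes with the required property contains a Euclidean neighbourhood of $\Pi_0$. This set is also constructible, because the property says that the $W$-cover of markings of the lines is irreducible. Hence it contains a dense Zariski open set. ∎

### Proof of Theorem B

Suppose that $V$ has points everywhere locally and that $V(k)=\varnothing$.

Then $V_{\bar k}$ is not a cone, since its vertex would be a linear space defined over $k$. It is also integral. Indeed, a product of three linear forms defines a cone, and the linear factor of any other reducible cubic defines a hyperplane over $k$.

*Linear subspaces.* Suppose that $\dim\operatorname{Sing}V\le n-4$. We claim that $V_{\bar k}$ contains no linear space of dimension $n-2$.

If two such spaces meet in dimension $n-4$, then in suitable coordinates the equation of $V$ lies in
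$$(x_1,x_2)\cap(x_3,x_4)=(x_1,x_2)(x_3,x_4).$$
It then has the form
$$\det\begin{pmatrix}0&x_3&x_4\\x_1&*&*\\x_2&*&*\end{pmatrix}$$
with linear entries, contrary to our assumption.

So any two such spaces meet in dimension $n-3$. They cut out pairwise incident lines on a general smooth surface section, so there are at most three of them. If there is at least one, their intersection is a $k$-linear subspace of $V$ of dimension at least $n-4\geq0$. This contradicts $V(k)=\varnothing$ and proves the claim.

Thus either $\dim\operatorname{Sing}V\ge n-3$, or Lemma 5.1 applies to $V_{\mathbf C}$.

*Locally soluble sections.* Choose a plane $\Pi$ over $k$ such that $V\cap\Pi$ is a geometrically integral curve. When Lemma 5.1 applies, choose $\Pi$ to satisfy its conclusion as well. By the Lang–Weil estimate and Hensel's lemma, $V\cap\Pi$ has a $k_v$-point for all $v$ outside a finite set $S_0$.

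For every $v$, the set $V(k_v)$ is Zariski dense in $V$. If there is a smooth $k_v$-point, this follows from the implicit function theorem. If there is a singular $k_v$-point, it is a double point, and projection from it shows that $V_{k_v}$ is rational.

The spaces $\Lambda\cong\mathbf P^3$ containing $\Pi$ are parametrised by $\mathbf P^{n-3}$. The projection $V\smallsetminus\Pi\to\mathbf P^{n-3}$ is dominant, so it is smooth at some $k_v$-point. Its image on $k_v$-points therefore contains a nonempty open set $\Omega_v$.

If $\Lambda\in\mathbf P^{n-3}(k)$ lies in $\Omega_v$ for all $v\in S_0$, then $X=V\cap\Lambda$ has points everywhere locally. It is a geometrically integral cubic surface, because its plane section $V\cap\Pi$ is geometrically integral.

*Conclusion.* If $\dim\operatorname{Sing}V\geq n-3$, choose such a $\Lambda$ by weak approximation. Then $X$ is singular. Singular cubic surfaces satisfy the Hasse principle by Skolem's theorem [Sk] (see also [CoT]), so $X(k)\ne\varnothing$.

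Otherwise, Lemma 5.1 and Hilbert's irreducibility theorem with weak approximation [Ek] give such a $\Lambda$ for which $X$ is smooth with Galois group $W$. Theorem A gives $X(k)\ne\varnothing$. Both cases contradict $V(k)=\varnothing$.

*The two special cases.* A determinantal cubic is singular wherever its matrix has rank at most one. For $n\ge4$ this locus is nonempty, of dimension at least $n-4$. So the hypersurfaces in part 1 are not determinantal.

A cubic form in at least ten variables has a nontrivial zero over every completion of $k$ [Le]. If it is determinantal, it depends on at most nine linear forms. It then defines a cone, and the vertex has a $k$-point. Otherwise the main assertion applies. This proves part 2. ∎
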